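# List-decoding capacity, Gilbert–Varshamov codes and Minkowski lattices in subexponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every fixed alphabet, including the binary one, we give explicit codes with rate arbitrarily close to list-decoding capacity that are list decodable from worst-case errors in time $\exp(O(N^{1-c}))$. At every relative distance, we give codes arbitrarily close to the Gilbert–Varshamov bound that are constructed, encoded and decoded deterministically in the same time. We also construct $N$-dimensional lattices of packing density $2^{-(1+\varepsilon)N}$ deterministically in that time. Here $c>0$ depends on the fixed parameters. To my knowledge, only exponential-time algorithms were known for the two binary coding problems and for the lattice problem.

## 1. Introduction

Fix an integer $q\ge2$ and put $\Sigma=\{0,\dots,q-1\}$. Let $H_q$ be the $q$-ary entropy function. Fix rationals $0<\delta<1-1/q$ and $0<R<1-H_q(\delta)$, and write
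$$H=H_q(\delta),\qquad \varepsilon=1-H-R>0.$$
The rate $1-H$ is both the list-decoding capacity at radius $\delta$ and the Gilbert–Varshamov (GV) bound at relative distance $\delta$.

The length $N$ is always sufficiently large. *Subexponential* means $\exp(O(N^{1-c}))$, where $c>0$ and all implied constants may depend on the fixed parameters.

### 1.1 Previous results

**List decoding.** Capacity is achievable in polynomial time over large alphabets [GR08]. Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ26] recently achieved it for Reed–Solomon codes over prime fields; see also [Jer26, HKS26]. Over a fixed alphabet the problem is open [KR26, §8].

For binary codes, Guruswami and Rudra [GR09] decode in polynomial time up to the Blokh–Zyablov bound. This gives rate $\Omega(\eta^3)$ at radius $1/2-\eta$, where capacity is $\Theta(\eta^2)$. Random concatenated codes achieve capacity [GR10], but I know of no $2^{o(N)}$-time worst-case decoder for any binary family approaching capacity, explicit or random.

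**The GV bound.** The constructions of Gilbert [Gil52] and Varshamov [Var57] take exponential time. So does the $O(Nq^{RN})$-time algorithm of Porat and Rothschild [PR11]. Ta-Shma's explicit binary codes have distance $1/2-\eta$ and rate $\eta^{2+o(1)}$ [Ta17]; see also [HMZ26]. I know of no deterministic $2^{o(N)}$-time encoder for binary codes approaching the GV bound at any fixed $\delta$.

Randomized concatenated codes attain the bound [Tho83]. Efficient decoding up to half the GV distance was known for rates up to about $0.02$ [GI04, KRRSS21].

**Lattices.** The Minkowski–Hlawka theorem gives lattices of density $2^{-N}$, and known improvements are by polynomial factors [Kla25, AGZ26]. Effective versions search families of at least exponential size [Rus89, GZ07, Mou17]. Algebraic constructions have exponentially smaller density, for example about $2^{-1.39N}$ [RT90].

### 1.2 New results

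**Theorem 1 (list decoding).**

(a) Let $H/(1-R)<\theta<1$. Write the symbols of a suitable prime-field Reed–Solomon code in base $q$. This gives a code in $\Sigma^N$ of rate at least $R$, constructible and encodable in deterministic polynomial time. All codewords within distance $\delta N$ of any word can be listed deterministically in time $\exp(O(N^\theta))$.

(b) One can sample in polynomial time a code of rate at least $R$ that has a polynomial-time encoder and a subexponential-time list decoder for radius $\delta N$. With probability $1-e^{-\Omega(N)}$, every list has size at most $\lfloor1/\varepsilon\rfloor$.

**Theorem 2 (GV codes).** There are codes in $\Sigma^N$ of rate at least $R$ and minimum distance greater than $\delta N$ for which construction, encoding, and list decoding from $\delta N$ errors all take deterministic subexponential time. In particular, they are uniquely decodable from $\delta N/2$ errors in that time.

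**Theorem 3 (lattices).** For every $\varepsilon>0$, a deterministic subexponential-time algorithm outputs a number $r$ and a basis of a full-rank lattice $\mathcal L\subseteq\mathbb Z^N$ with minimum distance greater than $r$ and
$$\operatorname{vol}(\mathrm{Ball}(r/2))/\det\mathcal L\ \ge\ 2^{-(1+\varepsilon)N}.$$
Targets within distance $r/2$ of $\mathcal L$ can be decoded in subexponential time. Such a lattice can also be sampled, with probability $1-o(1)$, in polynomial time from $O(N^{1-c})$ random bits.

These theorems do not give polynomial time: $c$ tends to zero with the gap $\varepsilon$. The codes in Theorems 1 and 2 are nonlinear.

### 1.3 Method and credit

Our codes share features with the design of Maeda and Kondo [MK26], which builds on [DMW24]. They use one inner map at every coordinate and take the outer code to be a subcode of an algebraic code. The subcode inherits the ambient decoder, and dual distance controls a high-moment calculation of its minimum distance. They obtain low-rate GV asymptotics from a linear number of random bits.

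Like them, we use one inner map and a subcode that inherits the ambient decoder. Our proofs rest on two new ingredients.

1. **A soft decoder for Reed–Solomon codes that nearly reaches the entropy limit (§2).** It uses the hidden-derivative substitution of [BCPZZ26], with the derivative order left free as in [Jer26]. We take the order to be a power of the field size. As in [KV03], multiplicities depend on the symbol, but ours are *logarithmic* in its likelihood. This makes the decoder insensitive to how errors are distributed among inner blocks.

2. **An isolation theorem (§§4–5).** In *every* coset of a small Reed–Solomon subcode, almost every word is far from all other words of the concatenated code. We show that the neighbours of a word are low-degree functions of its position in the coset. We then bound a high moment using the subcode's dual distance and Bézout's inequality.

We use three standard results.

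* **(F1)** If polynomials of degree at most $D\ge1$ in $t$ variables have finitely many common zeros over an algebraically closed field, then they have at most $D^t$ common zeros (Bézout's inequality; see [Hei83]).
* **(F2)** For prime $p$, an absolutely irreducible polynomial in $\mathbb F_p[U,U']$ of degree $\Delta<p$ has $O(p+\Delta^{4/3}p^{2/3})$ zeros in $\mathbb F_p^2$, with an absolute constant. This is Weil's bound for $\Delta\le p^{1/4}$ and Voloch's bound [Vol89] otherwise; see [SV20, §2.2].
* **(F3)** The field $\mathbb F_{p^m}$ can be constructed deterministically in time $\mathrm{poly}(p,m)$ [Sho90].

## 2. Soft decoding near the entropy limit

Let $p$ be prime and let $\alpha_1,\dots,\alpha_n\in\mathbb F_p$ be distinct. Let $d\ge2$ be an integer and put $\lambda=2+\ln d$. We consider $s\in\{1,2\}$ unknown polynomials $f_\nu\in\mathbb F_p[X]_{<k_\nu}$, and put $K=\sum_\nu k_\nu$. Assume
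$$3d\lambda^2\le p,\qquad n/\lambda\le k_\nu\le n. \tag{1}$$

Hasse derivatives are defined by $f(X+T)=\sum_jf^{[j]}(X)T^j$. Let $Q$ be a polynomial over $\mathbb F_p$ in $X$ and the variables $Y_{\nu,j}$, for $1\le\nu\le s$ and $0\le j\le d$. Write $Q[f_1,\dots,f_s]\in\mathbb F_p[X]$ for the result of substituting $Y_{\nu,j}=f_\nu^{[j]}$.

The *weighted degree* gives $X$ weight $1$ and $Y_{\nu,j}$ weight $k_\nu$. It bounds the degree of $Q[f_1,\dots,f_s]$. Call $Q$ *small* if its total $Y$-degree is less than $p$ and its weighted degree is less than $p^2$.

**Lemma 4 (interpolation).** For $1\le i\le n$, let $P_i:\mathbb F_p^s\to\mathbb R_{\ge0}$ satisfy $\sum_yP_i(y)\le1$. There is a small $Q\ne0$ such that $Q[f_1,\dots,f_s]=0$ whenever
$$\sum_{i=1}^n\ln\frac1{P_i(f_1(\alpha_i),\dots,f_s(\alpha_i))}\ \le\ (sn-K)\ln d-9n. \tag{2}$$
If the values $P_i(y)$ are rationals with $\mathrm{poly}(p)$ bits, then $Q$ can be found in time $p^{O(d)}$.

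*Proof.* Write $\ln^+x=\max(0,\ln x)$. Choose integers $D$ and $m_{i,y}\ge0$ with
$$0\le D-d(K\lambda+n)\le2,\qquad 0\le d\ln^+\!\big(d^sP_i(y)/3\big)-m_{i,y}\le2.$$
We seek $Q$ of weighted degree less than $D$. Since $D\le3dn\lambda$, condition (1) shows that any such $Q$ is small.

*The constraints.* For each $i$ and $y\in\mathbb F_p^s$, substitute
$$X=\alpha_i+T,\qquad Y_{\nu,0}=y_\nu+E_\nu-\sum_{j=1}^d(-T)^jY_{\nu,j}. \tag{3}$$
Expand the result in monomials $T^rE^hY^u$, where $h\in\mathbb Z_{\ge0}^s$ and $Y^u$ involves only variables with $j\ge1$. Require the coefficient to vanish whenever $r+d|h|<m_{i,y}$. These are homogeneous linear conditions on $Q$.

Suppose $f_\nu(\alpha_i)=y_\nu$ for all $\nu$. The identity $f(\alpha)=\sum_jf^{[j]}(\alpha+T)(-T)^j$ shows that (3) holds with $Y_{\nu,j}=f_\nu^{[j]}(\alpha_i+T)$ and with $E_\nu$ divisible by $T^{d+1}$. Hence $Q[f_1,\dots,f_s]$ vanishes to order at least $m_{i,y}$ at $\alpha_i$. Under (2), these orders sum to at least
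$$d(K\ln d+9n-n\ln3)-2n\ \ge\ d(K\ln d+6n)\ \ge\ D.$$
Therefore $Q[f_1,\dots,f_s]=0$. It remains to show that the constraints have a nonzero solution.

*Counting unknowns.* For $u=(u_{\nu,j})\in\mathbb Z_{\ge0}^{sd}$, put $\omega(u)=\sum_{\nu,j}j\,u_{\nu,j}$. Let $\Lambda(x)$ be the number of $u$ with $\omega(u)\le x$. Since $\Lambda$ grows polynomially, some integer $W\ge0$ maximizes $\Lambda(W)e^{-W/d}$. Thus
$$\Lambda(W+r)\le e^{r/d}\Lambda(W)\qquad\text{for every }r\in\mathbb Z. \tag{4}$$
Let $u$ be uniform subject to $\omega(u)\le W$. Applying (4) with negative $r$ gives
$$\mathbb E\,u_{\nu,j}=\sum_{a\ge1}\frac{\Lambda(W-aj)}{\Lambda(W)}\le\frac1{e^{j/d}-1}\le\frac dj.$$

Consider the $d^s\Lambda(W)$ monomials $Y^u\prod_\nu Y_{\nu,0}^{a_\nu}$ with $\omega(u)\le W$ and $0\le a_\nu<d$. Their average weighted degree is at most $K(d+d(1+\ln d))=Kd\lambda$. Multiply each of them by all powers of $X$ that keep the weighted degree below $D$. This gives at least
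$$d^s\Lambda(W)(D-Kd\lambda)\ \ge\ nd^{s+1}\Lambda(W)$$
monomials. Restrict $Q$ to their span.

*Counting constraints.* In (3), each new factor $Y_{\nu,j}$ comes with $T^j$. So only monomials $T^rE^hY^u$ with $\omega(u)\le W+r$ occur. A pair $(i,y)$ with $m_{i,y}=0$ imposes no conditions. By (4), a pair with $m=m_{i,y}>0$ imposes at most
$$\sum_h\ \sum_{0\le r<m-d|h|}\Lambda(W+r)\ \le\ \Lambda(W)\sum_h d\,e^{m/d-|h|}\ \le\ 2.6\,d\,e^{m/d}\Lambda(W)$$
conditions, because $(1-1/e)^{-2}<2.6$. For such a pair, $e^{m/d}\le d^sP_i(y)/3$. Summing over $(i,y)$ gives fewer than $nd^{s+1}\Lambda(W)$ conditions. So a nonzero solution exists.

To find one, solve the constraints over all $p^{O(d)}$ monomials of weighted degree less than $D$. ∎

The next lemma uses Kopparty's power-series method [Kop15]. Jeronimo [Jer26] runs that method with a symbolic parameter. We need an entire polynomial as the parameter, and we need the degree bound $k_1/d$.

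**Lemma 5 (solutions).** Let $Q\ne0$ be small.

(a) If $s=1$, then $Q[g]=0$ has at most $p^{6d+6}$ solutions $g\in\mathbb F_p[X]_{<k_1}$. They can be listed in time $p^{O(d)}$.

(b) If $s=2$, there are a set $Z_0$ of at most $p^{6d+6}$ polynomials and a family $\mathcal F$ of at most $p^{12d+6}$ maps
$$\Phi:\mathbb F_p[X]_{<k_2}\to\mathbb F_{p^2}[X]_{<k_1}$$
with the following properties.

* The coefficients of $\Phi(z)$ are polynomials of degree at most $k_1/d$ in the coefficients of $z$.
* If $g\in\mathbb F_p[X]_{<k_1}$, $z\in\mathbb F_p[X]_{<k_2}\setminus Z_0$ and $Q[g,z]=0$, then $g=\Phi(z)$ for some $\Phi\in\mathcal F$.

*Proof.* We treat both parts together; in (a), omit $z$. Write $Y_j=Y_{1,j}$ and $\partial_j=\partial/\partial Y_j$.

*Reduction to a nonsingular equation.* View $Q$ as a polynomial in $Y_0,\dots,Y_d$. Choose a monomial $Y^u$ of maximal total degree, and let $Q_u\ne0$ be its coefficient. Differentiating one variable at a time gives a chain
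$$Q=G_0,\ G_1,\ \dots,\ G_{|u|}=u!\,Q_u.$$
Here $u!\ne0$ because $|u|<p$. In (a), $Q_u$ is a nonzero polynomial in $X$. In (b), put $Z_0=\{z:Q_u[z]=0\}$; part (a) bounds its size.

Let $(g,z)$ be a solution with $z\notin Z_0$. The first member of the chain vanishes at $(g,z)$ and the last does not. So some member $G$ has $G[g,z]=0$ and $(\partial_jG)[g,z]\ne0$ for some $j$. Take the largest such $j$. By smallness, there is $\beta\in\mathbb F_{p^2}$ with
$$\zeta:=(\partial_jG)[g,z](\beta)\ne0.$$

*The recursion.* Put $T=X-\beta$, and write $g=\sum g_\tau T^\tau$ and $z=\sum z_\tau T^\tau$. Let $3d\le\tau<k_1$. Let $g_{<\tau}$ be the truncation of $g$ below $T^\tau$, and put $v=g-g_{<\tau}$. Taylor expansion at $(g,z)$ gives
$$G[g_{<\tau},z]\equiv-\sum_{i\le j}(\partial_iG)[g,z]\;v^{[i]}\pmod{T^{2(\tau-d)}}.$$
Since $2(\tau-d)>\tau$, we may compare coefficients of $T^{\tau-j}$:
$$g_\tau=-\frac{[T^{\tau-j}]\,G[g_{<\tau},z]}{\zeta\binom\tau j}. \tag{5}$$
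The binomial coefficient is nonzero because $\tau<p$.

Call the following a *datum*: $G$, $j$, $\beta$, $\zeta$, and the coefficients $g_\tau,z_\tau$ for $\tau<3d$. There are at most $p^{6d+6}$ data in (a) and at most $p^{12d+6}$ in (b). In (a), the datum determines $g$ through (5). Trying every datum proves (a).

*The degree bound.* In (b), fix a datum and regard the $z_\tau$ with $3d\le\tau<k_2$ as variables. Then (5) defines each $g_\tau$ as a polynomial in these variables. We claim that its degree is at most $(\tau-2d)/d$ for $\tau\ge3d$.

The numerator of (5) is a linear combination of products of factors $g_{\tau'}$ with $3d\le\tau'<\tau$ and $z_{\tau'}$ with $\tau'\ge3d$. By induction, a factor of index $\tau'$ has degree at most $(\tau'-2d)/d$. Each such factor comes with at least $\tau'-d$ powers of $T$. So the indices $\tau_1,\dots,\tau_\ell$ in a product satisfy $\sum_a(\tau_a-d)\le\tau$.

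If $\ell\ge2$, the product has degree at most $(\tau-\ell d)/d\le(\tau-2d)/d$. If $\ell=1$, the factor is a variable or an earlier $g_{\tau'}$, and the bound again holds. This proves the claim.

The $z_\tau$ are linear forms in the coefficients of $z$. So each datum gives a map $\Phi(z)=\sum_{\tau<k_1}g_\tau(X-\beta)^\tau$ of the required degree. ∎

**Corollary 6 (soft decoding).** Let $s=1$ and $k=k_1$, and let the $P_i$ be rational weights as in Lemma 4. In deterministic time $p^{O(d)}$ one can compute a list of at most $p^{6d+6}$ polynomials that contains every $f\in\mathbb F_p[X]_{<k}$ with
$$\sum_i\ln\frac1{P_i(f(\alpha_i))}\le(n-k)\ln d-9n.$$

## 3. List decoding: proof of Theorem 1

In §§3–5, let $b=\lceil\log_qN\rceil$, let $p$ be a prime in $(q^b/2,q^b]$, and put $n=\lfloor N/b\rfloor$ and $\alpha_i=i$. Then
$$p=\Theta(N),\qquad n\le p,\qquad n\ln p=(1-o(1))N\ln q.$$
Put $k_0=\lceil RN/\log_qp\rceil=(R+o(1))n$. A code with $p^{k_0}$ words has rate at least $R$.

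Let $\mathrm{dig}:\mathbb F_p\to\Sigma^b$ be base-$q$ expansion, which is injective. For any inner map $\psi:\mathbb F_p\to\Sigma^b$, define
$$C_\psi(f)=\big(\psi(f(\alpha_1)),\dots,\psi(f(\alpha_n)),0,\dots,0\big)\in\Sigma^N.$$

For $u,v\in\Sigma^b$, put
$$\mu(u,v)=\Big(\frac\delta{q-1}\Big)^{\operatorname{dist}(u,v)}(1-\delta)^{b-\operatorname{dist}(u,v)}.$$
Then $\sum_u\mu(u,v)=1$. Let $x,y\in\Sigma^N$ have blocks $x_i,y_i$. Since $\delta/(q-1)<1-\delta$,
$$\operatorname{dist}(x,y)\le\delta N\quad\Longrightarrow\quad\sum_{i=1}^n\ln\frac1{\mu(x_i,y_i)}\le HN\ln q. \tag{6}$$

**Proposition 7.** Fix $\rho,\theta\in(0,1)$ and $\kappa\ge0$ with $H+\kappa<\theta(1-\rho)$. Let $k=(\rho+o(1))n$ and $d=\lceil p^\theta\rceil$. Suppose $\psi$ is at most $w$-to-one, where $w\le p^{\kappa+o(1)}$. Then, for every $y\in\Sigma^N$, at most $p^{6d+6}$ polynomials $f$ of degree less than $k$ satisfy $\operatorname{dist}(C_\psi(f),y)\le\delta N$. They can be listed in time $p^{O(d)}$.

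*Proof.* Condition (1) holds for large $N$. Take $P_i(a)=\mu(\psi(a),y_i)/w$, which sums to at most $1$. By (6), each such $f$ satisfies
$$\sum_i\ln\frac1{P_i(f(\alpha_i))}\le(H+\kappa+o(1))\,n\ln p.$$
On the other hand, $(n-k)\ln d-9n=(\theta(1-\rho)+o(1))\,n\ln p$. Apply Corollary 6 and discard the polynomials that are too far from $y$. ∎

*Proof of Theorem 1.* (a) Apply Proposition 7 with $\psi=\mathrm{dig}$, $\kappa=0$, $k=k_0$, and an exponent strictly between $H/(1-R)$ and $\theta$.

(b) We prune the lists by a random subcode, in the manner of [GW13]. Put $L=\lfloor1/\varepsilon\rfloor$, fix $\eta$ with $1/(L+1)<\eta<\varepsilon$, and let $t=\lceil\eta N/\log_qp\rceil$.

Sample an $(L+1)$-wise independent function $h:\mathbb F_p[X]_{<k_0}\to\mathbb F_p[X]_{<t}$ with uniform values. For example, take $t$ coordinates of a random polynomial of degree at most $L$ over $\mathbb F_{p^{k_0+t}}$. Encode the message $M$ as $C_{\mathrm{dig}}(X^tM+h(M))$.

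The ambient code has dimension $(R+\eta+o(1))n$, and $R+\eta<1-H$. By Proposition 7, it has a subexponential-time decoder with lists of size at most $S=e^{o(N)}$. Filtering these lists decodes the subcode.

Any $L+1$ distinct ambient words all lie in the subcode with probability at most $p^{-t(L+1)}$. Hence some ball of radius $\delta N$ contains $L+1$ codewords with probability at most
$$q^N(Sq^{-\eta N})^{L+1}=e^{-\Omega(N)}.\qquad∎$$

## 4. One inner map

Strict concavity of $H_q$ gives $\delta/H<1-1/q$. Fix rationals $\delta'$ and $\gamma>0$ with
$$\delta/H\le\delta'<1-1/q,\qquad \gamma\le\varepsilon/5,\qquad 10\gamma\le1-H_q(\delta').$$
Put $w=2\lceil p^{3\gamma}\rceil$. The *close pairs* of an inner map $\psi$ form the set
$$\Gamma=\{(a,a')\in\mathbb F_p^2:\ a\ne a',\ \operatorname{dist}(\psi(a),\psi(a'))\le\delta'b\}.$$

**Lemma 8.** In deterministic time $p^{O(w)}$ one can find an at most $w$-to-one map $\psi$ with the following property. There is a family $\mathcal A\subseteq\mathbb F_p[U,U']$ of polynomials of degree $O(p^{1-\gamma})$ that vanish on $\Gamma$ and have finitely many common zeros over $\overline{\mathbb F}_p$.

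*Proof.* We take $\psi=\mathrm{dig}\circ\pi$ for a nonconstant $\pi\in\mathbb F_p[X]_{<w}$. Such a map is at most $w$-to-one.

A ball of radius $\delta'b$ in $\Sigma^b$ has size $V\le q^{bH_q(\delta')}\le2p^{1-10\gamma}$. So every horizontal or vertical line contains at most $wV\le6p^{1-7\gamma}$ points of $\Gamma$, and
$$|\Gamma|\le6p^{2-7\gamma}. \tag{7}$$
For $A\in\mathbb F_p[U,U']$, let $\Gamma_A$ be the set of zeros of $A$ in $\Gamma$.

*Step 1: choose $\pi$ so that $|\Gamma_A|\le\Delta p^{1-\gamma}$ for every irreducible $A$ of degree $\Delta\le p^\gamma$.*

If $A$ involves only one variable, this follows from the bound on lines. Otherwise $A$ has at most $\Delta p$ zeros in $\mathbb F_p^2$, and each field element is a coordinate of at most $2\Delta$ of them.

Choose $\pi$ uniformly from $\mathbb F_p[X]_{<w}$, so that its values are $w$-wise independent. Count the ordered $(w/2)$-tuples of points of $\Gamma_A$ whose $w$ coordinates are all distinct. The expected count is at most $(\Delta p\cdot V/p)^{w/2}$. If $|\Gamma_A|>\Delta p^{1-\gamma}$, then choosing the points one at a time shows that the count is at least
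$$(\Delta p^{1-\gamma}-2\Delta w)^{w/2}\ge(\Delta p^{1-\gamma}/2)^{w/2}.$$
By Markov's inequality, this has probability at most $(4p^{-9\gamma})^{w/2}\le p^{-\gamma w}$.

There are at most $p^{(p^\gamma+1)^2}=p^{o(w)}$ choices of $A$, and $\pi$ is constant with probability $p^{1-w}$. So a suitable nonconstant $\pi$ exists. Exhaustive search over $\pi$ and $A$ finds it in time $p^{O(w)}$.

*Step 2: for an absolute constant $C\ge1$, every irreducible $A$ of degree $\Delta\le p^{1-3\gamma}$ has $|\Gamma_A|\le C\Delta p^{1-\gamma}$.*

By Step 1, we may assume $\Delta>p^\gamma$. If $A$ is absolutely irreducible, apply (F2): both $p$ and $\Delta^{4/3}p^{2/3}$ are at most $\Delta p^{1-\gamma}$. Otherwise every $\mathbb F_p$-zero of $A$ lies on all of its conjugate components. Bézout's theorem then gives at most $\Delta^2\le\Delta p^{1-\gamma}$ zeros.

*Step 3: construct $\mathcal A$.*

If $\Gamma$ is empty, take $\mathcal A=\{1\}$. Otherwise, counting monomials gives a nonzero $A$ vanishing on $\Gamma$, of degree at most $\sqrt{2|\Gamma|}$. By (7), this degree is at most $p^{1-3\gamma}$. Remove repeated factors and write $A=\prod_iA_i$, with $A_i$ irreducible of degree $\Delta_i$.

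Put $D'=\lceil2Cp^{1-\gamma}\rceil$. Modulo $A_i$, the polynomials of degree at most $D'$ form a space of dimension
$$\Delta_i(2D'+3-\Delta_i)/2\ >\ \Delta_iD'/2\ \ge\ |\Gamma_{A_i}|.$$
So some $B_i$ of degree at most $D'$ vanishes on $\Gamma_{A_i}$ and is not divisible by $A_i$.

Let $\mathcal A$ consist of $A$ and all the polynomials $B_iA/A_i$. They vanish on $\Gamma$ and have degree $O(p^{1-\gamma})$. A common zero lies on some $A_i$, and also on $B_iA/A_i$, which is coprime to $A_i$. Hence there are finitely many common zeros. ∎

## 5. Isolation: proof of Theorem 2

Fix $\psi$ from Lemma 8, and put
$$d=\lceil p^{1-\gamma/2}\rceil,\qquad t=\lceil60d/\gamma\rceil,\qquad k=k_0+t=(R+o(1))n.$$
Call $f\in\mathbb F_p[X]_{<k}$ *isolated* if
$$\operatorname{dist}(C_\psi(f),C_\psi(g))>\delta N\qquad\text{for all }g\in\mathbb F_p[X]_{<k}\setminus\{f\}.$$

**Theorem 9.** For every $f_0\in\mathbb F_p[X]_{<k}$, the polynomial $f_0+z$ is isolated for all but a $p^{-d}$ fraction of $z\in\mathbb F_p[X]_{<t}$.

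*Proof.* Fix $f_0$. Call $(g,z)$ a *conflict* if $g\in\mathbb F_p[X]_{<k}$, $z\in\mathbb F_p[X]_{<t}$, $g\ne f_0+z$, and
$$\operatorname{dist}(C_\psi(g),C_\psi(f_0+z))\le\delta N.$$

*Step 1: all conflicts satisfy one differential equation.* We apply Lemma 4 with $s=2$, $k_1=k$ and $k_2=\lceil n/\lambda\rceil$. For large $N$, condition (1) holds and $t\le k_2=o(n)$. Use the weights
$$P_i(a',a)=\frac{\mu\big(\psi(a'),\,\psi(f_0(\alpha_i)+a)\big)}{wp},$$
which sum to at most $1$.

For a conflict, (6) bounds the left side of (2) by
$$(1+H+3\gamma+o(1))\,n\ln p.$$
The right side of (2) is
$$\big((2-R)(1-\gamma/2)+o(1)\big)\,n\ln p\ \ge\ (1+H+\varepsilon-\gamma+o(1))\,n\ln p.$$
Since $\varepsilon\ge5\gamma$, every conflict satisfies (2).

Lemma 5(b) now supplies $Z_0$ and $\mathcal F$. Every conflict has $z\in Z_0$ or has $g=\Phi(z)$ for some $\Phi\in\mathcal F$. Each $\Phi$ has degree at most $k/d\le p^{\gamma/2}$.

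*Step 2: a conflict produces many close pairs.* The polynomials $g$ and $f_0+z$ agree at fewer than $k$ points. At most $\delta N/(\delta'b)\le(H+o(1))n$ blocks of their encodings differ in more than $\delta'b$ positions. Since $1-R-H=\varepsilon$, at least $\varepsilon n/2$ indices $i$ satisfy
$$\big(f_0(\alpha_i)+z(\alpha_i),\ g(\alpha_i)\big)\in\Gamma. \tag{8}$$

*Step 3: the $t$-th moment.* Fix $\Phi\in\mathcal F$ and a set $J$ of $t$ indices. Consider the following system in the $t$ coefficients of $z$, over $\overline{\mathbb F}_p$:
$$A\big(f_0(\alpha_i)+z(\alpha_i),\ \Phi(z)(\alpha_i)\big)=0\qquad(A\in\mathcal A,\ i\in J). \tag{9}$$
By Lemma 8, the system confines each $z(\alpha_i)$, $i\in J$, to a finite set. These $t$ values determine $z$, so (9) has finitely many solutions. Its equations have degree at most $C'p^{1-\gamma/2}$ for a constant $C'$. By (F1), it has at most $(C'p^{1-\gamma/2})^t$ solutions.

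If $(\Phi(z),z)$ is a conflict, then (8) shows that $z$ solves (9) for at least $\binom{\lceil\varepsilon n/2\rceil}{t}$ sets $J$. Since $t\le\varepsilon n/4$, this is at least $(\varepsilon/4)^t\binom nt$. By double counting, the number of such $z$ is at most
$$\big(4C'p^{1-\gamma/2}/\varepsilon\big)^t\ \le\ p^{t-\gamma t/3}\ \le\ p^{t-20d}.$$

Summing over $\mathcal F$ and adding $Z_0$, the number of $z$ that occur in a conflict is at most
$$p^{6d+6}+p^{12d+6}\,p^{t-20d}\ \le\ p^{t-d}.\qquad∎$$

*Proof of Theorem 2.* Proposition 7 applies to $\psi$ with $\kappa=3\gamma$, $\rho=R$ and $\theta=1-\gamma/2$, because
$$\theta(1-R)\ge H+\varepsilon-\gamma/2>H+3\gamma.$$
So we can test whether $f$ is isolated in time $p^{O(d)}$, by list decoding the word $C_\psi(f)$.

To encode $M\in\mathbb F_p[X]_{<k_0}$, find the lexicographically first $z\in\mathbb F_p[X]_{<t}$ for which $X^tM+z$ is isolated, and output $C_\psi(X^tM+z)$. Theorem 9 guarantees that such a $z$ exists for every $M$. Distinct messages give distinct isolated polynomials. So the code has rate at least $R$ and minimum distance greater than $\delta N$.

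To list decode, apply Proposition 7 and read a message from each listed polynomial. Re-encode these messages and keep those whose encodings are within distance $\delta N$ of the received word.

Since $w=O(d)$ and $t=O(d)$, every step takes time $p^{O(d)}=\exp(O(N^{1-\gamma/2}\log N))$. ∎

**Remark.** Once $\psi$ has been found, choosing $z$ at random gives a polynomial-time randomized encoder. For every message, its output is isolated with probability at least $1-p^{-d}$. In that event, the message is uniquely recoverable in subexponential time from any $\delta N/2$ errors, even if the adversary sees $z$.

## 6. Lattices: proof of Theorem 3

The parameters in this section are chosen afresh, and $|\cdot|$ denotes the Euclidean norm.

**Parameters.** Put $\eta=\varepsilon/5$. Choose a large constant $\sigma\ge2$ for which $\rho=e^{-1/(2\sigma^2)}$ is rational. Choose a rational $\Theta$ with
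$$\sum_{x\in\mathbb Z}\rho^{x^2}\le\Theta\le\sqrt{2\pi}\,\sigma+2.$$
Put $h=\ln\Theta+\tfrac12$ and $h_0=\ln(\sqrt{2\pi e}\,\sigma)$. For large enough $\sigma$ we have $h\le h_0+\eta$. Let $r=\lfloor\sigma\sqrt N\rfloor$. Stirling's formula gives
$$\operatorname{vol}(\mathrm{Ball}(r))=e^{(h_0-o(1))N}.$$

Fix an integer $b\ge\max(3,9/\eta)$. Fix a rational $\theta\in(1-2/b,1)$ with $(h+9/b)/\theta\le h_0+3\eta$. Let $p$ be a prime in $(N,2N]$, and put
$$n=\lceil N/b\rceil,\qquad d=\lceil p^\theta\rceil,\qquad k=n-\Big\lceil\frac{hN+9n}{\ln d}\Big\rceil,\qquad B=\lfloor p^{1/b}\rfloor.$$
Then $k=(1-o(1))n$, and (1) holds. Take $\alpha_i=i$.

**The ambient lattice.** Split $x\in\mathbb Z^N$ into blocks $x_1,\dots,x_n$ of length $b$; the last block may be shorter. Apply to every block the homomorphism
$$\varphi(a)=\sum_ja_jB^{j-1}\bmod p.$$
Call a block *short* if all its entries have absolute value less than $B/2$. The map $\varphi$ is injective on short blocks of a given length. Indeed, a nonzero difference of two of them has entries bounded by $B-1$, so it gives a nonzero integer of absolute value less than $B^b\le p$.

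Define
$$\mathcal L_0=\{x\in\mathbb Z^N:\ \text{some }f\in\mathbb F_p[X]_{<k}\text{ has }f(\alpha_i)=\varphi(x_i)\text{ for all }i\}.$$
Then $\det\mathcal L_0=p^{n-k}\le e^{(h_0+3\eta+o(1))N}$.

**Claim.** For every $y\in\mathbb Z^N$, at most $p^{7d+6}$ points $x\in\mathcal L_0$ satisfy $|x-y|\le r$, and they can be listed in time $p^{O(d)}$.

*Proof.* Write $x-y=u+v$, where $v$ contains the entries of absolute value at least $B/2$ and $u$ contains the rest. The vector $v$ has at most $4r^2/B^2=O(N^{1-2/b})=o(d)$ nonzero entries, each bounded by $r$. So there are at most $p^d$ possibilities for $v$. Enumerate them.

For each $v$, define
$$P_i\big(\varphi(y_i+v_i+a)\big)=\prod_j\frac{\rho^{a_j^2}}\Theta$$
for short blocks $a$, and let $P_i$ be zero elsewhere. These weights are well defined and sum to at most $1$. The polynomial $f$ belonging to $x$ satisfies
$$\sum_i\ln\frac1{P_i(f(\alpha_i))}=N\ln\Theta+\frac{|u|^2}{2\sigma^2}\le hN\le(n-k)\ln d-9n.$$
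So Corollary 6 lists $f$. By injectivity on short blocks, $f$ and $v$ determine $u$, and hence $x$. ∎

**The sublattice.** We remove the short vectors by passing to a sublattice, as in [Kho05]. For $\xi\in\mathbb F_{p^{8d+8}}$, put
$$\mathcal L_\xi=\Big\{x\in\mathcal L_0:\ \sum_{j=1}^Nx(j)\,\xi^{j-1}=0\Big\},$$
where $x(j)$ is the $j$-th coordinate of $x$.

A nonzero $x$ with $|x|\le r<p$ is nonzero modulo $p$, so it lies in $\mathcal L_\xi$ for fewer than $N$ values of $\xi$. By the Claim with $y=0$, all but a $p^{-d}$ fraction of the $\xi$ give minimum distance greater than $r$. We can find such a $\xi$ deterministically in time $p^{O(d)}$. We can also sample one, with probability $1-o(1)$, from $O(d\log p)$ random bits.

The lattice $\mathcal L_\xi$ is defined by linear equations modulo $p$, so a basis is computable in polynomial time, using (F3). Its index in $\mathcal L_0$ is at most $p^{8d+8}=e^{o(N)}$. Therefore
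$$\frac{\operatorname{vol}(\mathrm{Ball}(r/2))}{\det\mathcal L_\xi}\ \ge\ 2^{-N}e^{-(3\eta+o(1))N}\ \ge\ 2^{-(1+\varepsilon)N}.$$

To decode a target within distance $r/2$ of the lattice, round it to $y\in\mathbb Z^N$. The desired lattice point is within $r/2+\sqrt N/2\le r$ of $y$, so the Claim lists it. This proves Theorem 3. ∎
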